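\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\im}{Im}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\der}{\mathrm{der}}
\newcommand{\hg}{\hat{\mathfrak g}}
\newcommand{\hm}{\hat{\mathfrak m}}
\newcommand{\hn}{\hat{\mathfrak n}}
\newcommand{\hl}{\hat{\mathfrak l}}

\begin{document}

\title{$R$-groups and parameters beyond the classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The tempered representations of a reductive group over a local field are the summands of representations induced from discrete series. The decomposition of such an induced representation is governed by the Knapp--Stein $R$-group, which is defined by the zeros of Plancherel measures. Arthur \cite{Art1} conjectured that this group can be read off from the centralizer of the Langlands parameter. Ban and Goldberg \cite{BG1} proved the conjecture for symplectic and orthogonal groups, under the assumptions of the M{\oe}glin--Tadi\'c classification. In this paper the group is arbitrary. In characteristic zero we prove the conjecture for all discrete series whose supercuspidal support is of inner type $A$. In positive characteristic we prove it whenever Arthur's group is defined.

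Let $F$ be a nonarchimedean local field and $G$ a connected reductive $F$-group, not necessarily quasi-split. We use the same letter for an $F$-group and its group of $F$-points. Let $P=MN$ be a parabolic subgroup, $A_M$ the split component of $M$, and $W=W(G,M)=N_G(M)/M$. Each reduced root $\alpha$ of $A_M$ in $N$ determines a Levi subgroup $M_\alpha$ in which $M$ is maximal. The group $W(M_\alpha,M)$ has order at most two, and $w_\alpha$ denotes its nontrivial element when there is one. For $\sigma$ in the set $\mathcal E_2(M)$ of discrete series, let $\mu_\alpha(\sigma)$ be the Plancherel measure relative to $M_\alpha$. Put
\[
\Delta'=\{\alpha\mid\mu_\alpha(\sigma)=0\},\qquad W(\sigma)=\{w\in W\mid w\sigma\cong\sigma\},
\]
and $R(\sigma)=\{w\in W(\sigma)\mid w\Delta'=\Delta'\}$.

\begin{theorem}[Knapp--Stein, Silberger \cite{KS,Sil}]\label{KS}
For $\alpha\in\Delta'$ the element $w_\alpha$ exists and fixes $\sigma$. If $W'$ is the group generated by these elements, then $W(\sigma)=R(\sigma)\ltimes W'$, and the commuting algebra of $\Ind_P^G\sigma$ is a twisted group algebra of $R(\sigma)$.
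\end{theorem}

Suppose $\sigma$ has an elliptic $L$-parameter $\varphi:W_F\times SL_2(\C)\to{}^LM$. Let $S_\varphi$ be the centralizer of its image in $\hat G$. The Weyl groups $W_\varphi$ and $W_\varphi^\circ$ of $S_\varphi$ and $S_\varphi^\circ$ are subgroups of $W$, and the Arthur $R$-group is
\[
R_{\varphi,\sigma}=\bigl(W_\varphi\cap W(\sigma)\bigr)\big/\bigl(W_\varphi^\circ\cap W(\sigma)\bigr).
\]

\begin{conjecture}[Arthur]\label{conj}
$R(\sigma)\cong R_{\varphi,\sigma}$.
\end{conjecture}

The conjecture goes back to Shelstad \cite{Shel} for real groups and Keys \cite{Keys} for principal series. For quasi-split classical groups it is now part of the endoscopic classification \cite{Art3,Mok}. There are extensions to $GSpin$ groups \cite{BG2}, to similitude groups \cite{Xu}, and to inner forms of classical groups and of $SL_n$ and $SU_n$ \cite{CL,CG}. Choiy \cite{Ch} passes, under a working hypothesis, between groups with the same derived group. For exceptional groups, the results we know of concern $G_2$ \cite{GS}, or special families such as principal series and unipotent representations.

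To state the conjecture in general one needs a parameter. Fargues and Scholze \cite{FS} attach a semisimple parameter $\lambda_\sigma:W_F\to{}^LM$ to every irreducible $\sigma$. By an \emph{elliptic parameter of $\sigma$} we mean an elliptic $L$-parameter whose infinitesimal parameter is $\lambda_\sigma$. There is at most one (Lemma~\ref{elliptic}). We say that a reductive group is of \emph{inner type $A$} if its adjoint group is a product, possibly empty, of groups $\Res_{E/F}PGL_m(D)$ with $D$ a central division algebra over $E$.

\begin{theorem}\label{main}
Let $G$ be a connected reductive $F$-group, $M$ a Levi subgroup, and $\sigma\in\mathcal E_2(M)$.
\begin{enumerate}
\item[(a)] Suppose $F$ has characteristic zero and the supercuspidal support of $\sigma$ lies on a Levi subgroup of inner type $A$. Then $\sigma$ has an elliptic parameter $\varphi$, and $R(\sigma)\cong R_{\varphi,\sigma}$.
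\item[(b)] Suppose $F$ has positive characteristic. If $\varphi$ is an elliptic parameter of $\sigma$, then $R(\sigma)\cong R_{\varphi,\sigma}$.
\item[(c)] Suppose $F$ has characteristic zero and $G$ is quasi-split. If $G_\der$ is a central quotient of a product of Weil restrictions of groups $SU_n$ and $SO_n$, the conclusion of {\rm(a)} holds for all $\sigma$. If $G$ is split of type $E_6$, the conclusion of {\rm(b)} holds for all $\sigma$.
\end{enumerate}
\end{theorem}

Part (a) is the main result. It places no condition on $G$, on $M$, on the residue characteristic, or on the depth or genericity of $\sigma$. It covers every discrete series of every Levi subgroup of inner type $A$, for instance in $F_4$, $E_7$ and $E_8$. By Kneser's theorem this includes the minimal Levi subgroup of every group. It also settles the conjecture for every proper Levi subgroup of the triality forms of $D_4$ and of the non-split inner forms of split $E_6$. Parts (a) and (b) are independent of the endoscopic classification. Part (c) uses \cite{Art3,Mok,DHKZ}, and inherits their dependence on the twisted weighted fundamental lemma.

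The essential step is the following case of Langlands' conjecture on Plancherel measures. The functions $\mu(\sigma,s)$ and $\gamma(\lambda_\sigma,s)$ are defined in Section~\ref{planch}. Up to a monomial in $q^{-s}$, the second is the Artin $\gamma$-factor at $0$ of the adjoint action on $\hg/\hm$.

\begin{theorem}\label{mu}
Let $M$ be a maximal Levi subgroup of $G$, and $\sigma$ an irreducible representation of $M$. If $F$ has characteristic zero, assume that the supercuspidal support of $\sigma$ lies on a Levi subgroup of inner type $A$. Then $\mu(\sigma,s)$ and $\gamma(\lambda_\sigma,s)$ have the same zeros and poles, with multiplicities.
\end{theorem}

In positive characteristic this is essentially due to Gan and Lomel\'i \cite[\S6]{GaL}, and we include a proof for completeness. In characteristic zero, Shahidi \cite{Sha} expressed Plancherel measures of generic representations through his own $\gamma$-factors. For general linear groups these have been compared with Artin factors in the Rankin--Selberg case, for exterior squares, symmetric squares and Asai representations \cite{Hen,CST}, for Asai cubes \cite{HL}, and in cases accessible by low-rank functoriality, such as \cite{KiS}. Theorem~\ref{mu} also covers the exterior cubes of $GL_6$, $GL_7$ and $GL_8$ and the triple product of $GL_2\times GL_3\times GL_5$, for which we know of no earlier comparison. For the exterior cube of $GL_6$, stability under ramified twists was proved only recently, by Deng and She \cite{DS}.

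As in \cite{Sha,Hen,GaL}, we compare the functional equation of an Eisenstein series with that of a Galois $L$-function. The Galois representations that arise here are not known to be automorphic. However, the weights of the adjoint action on $\hn$ are distinct, so these representations are regular once the Hodge--Tate numbers are far apart. The potential automorphy theorem of Patrikis and Taylor \cite{PT} then supplies the functional equation. A twisting argument isolates one place, and no stability theorem is needed.

Theorem~\ref{main} falls short of the full conjecture. In characteristic zero we do not treat the remaining supercuspidal supports, such as those on the Levi subgroup $E_7$ of $E_8$. Symplectic groups are absent from (c) because $\lambda_\sigma$ is not known in general to agree with Arthur's parameter, for which the conjecture is known. In positive characteristic we do not prove that $\sigma$ has an elliptic parameter (see \cite{GHS}); this is presupposed in the definition of $R_{\varphi,\sigma}$.

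Section 2 fixes notation. In Section 3 we compute centralizers and reduce the conjecture to a statement in rank one. Section 4 contains the global argument and its application to function fields, and Section 5 completes the proof of Theorem~\ref{mu}. We prove parts (a) and (b) of Theorem~\ref{main} in Section 6, and part (c) in Section 7.

\section{Preliminaries}

\subsection{Notation}\label{notation}

Let $q$ be the order of the residue field of $F$. Class field theory is normalized so that uniformizers correspond to geometric Frobenius elements. We write $\hg$, $\hm$, $\hn$ for the Lie algebras of $\hat G$, $\hat M$ and the unipotent radical of $\hat P$. Put $A_{\hat M}=(Z(\hat M)^{W_F})^\circ$. This torus has the same dimension as $A_M$. For nonzero meromorphic functions on $\C$, the relation $f_1\sim f_2$ means that $f_1/f_2$ has no zeros or poles.

For a semisimple representation $U$ of $W_F$, put
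\[
d(U)=\dim U^{W_F}-\dim(U\otimes|\cdot|)^{W_F}.
\]
This is the order at $s=0$ of $L(1+s,U)/L(s,U)$.

In characteristic zero we use the following facts \cite[\S2]{Tad}. Let $M'\to M$ induce an isomorphism of adjoint groups. The pull-back of an irreducible representation of $M$ is a finite direct sum of irreducible representations, which are conjugate under $M$. Every irreducible representation of $M'$ that is trivial on the kernel occurs in such a pull-back. Supercuspidal representations and discrete series correspond to representations of the same kind.

\subsection{Parameters}

An $L$-parameter $\varphi$ of $M$ is \emph{elliptic} if $Z_{\hat M}(\im\varphi)^\circ=A_{\hat M}$. Its infinitesimal parameter is
\[
\lambda_\varphi(w)=\varphi\bigl(w,\operatorname{diag}(|w|^{1/2},|w|^{-1/2})\bigr).
\]
Parameters are taken up to $\hat M$-conjugacy. We regard $\lambda_\sigma$ as complex, through an isomorphism $\overline\Q_\ell\cong\C$. It has the following properties, by \cite[Theorem I.9.6]{FS} and, for the last, \cite[Theorem 1.0.3]{HKW}.

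\begin{enumerate}
\item[(L1)] If $M'\to M$ induces an isomorphism of adjoint groups and $\sigma'$ is a constituent of the pull-back of $\sigma$, then $\lambda_{\sigma'}$ is the image of $\lambda_\sigma$. In particular this applies to automorphisms of $M$.
\item[(L2)] The map $\sigma\mapsto\lambda_\sigma$ is compatible with twists by characters, central characters, products and Weil restriction. For tori it is given by class field theory.
\item[(L3)] If $\sigma$ is a subquotient of a representation induced from an irreducible representation $\tau$ of a Levi subgroup $L$, then $\lambda_\sigma$ is the composite of $\lambda_\tau$ with ${}^LL\subset{}^LM$.
\item[(L4)] In characteristic zero, for a discrete series $\sigma$ of $GL_m(D)$, $\lambda_\sigma$ is the infinitesimal parameter of the Jacquet--Langlands transfer of $\sigma$ under the usual local Langlands correspondence.
\end{enumerate}

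\subsection{Plancherel measures}\label{planch}

Let $\nu$ be a rational character of $M$ with $\langle\nu,\beta^\vee\rangle>0$ for all absolute roots $\beta$ in $N$. One example is the determinant on the Lie algebra of $N$. For $\sigma$ irreducible, put $\sigma_s=\sigma\otimes|\nu|^s$. The composite $J_{P|\bar P}(\sigma_s)J_{\bar P|P}(\sigma_s)$ of standard intertwining operators is a scalar, which we write as $\mu(\sigma,s)^{-1}$. It is a nonzero rational function of $q^{-s}$ \cite[\S IV.3]{Wal}. We write $\mu^G$ when the group must be specified. For $\sigma\in\mathcal E_2(M)$, $\mu_\alpha(\sigma)$ is a positive multiple of $\mu^{M_\alpha}(\sigma,0)$.

Dual to $\nu$ is a cocharacter $\hat\nu$ of $A_{\hat M}$. Write $\hn=\bigoplus_{i>0}\hn_i$, where $\hat\nu(t)$ acts on $\hn_i$ by $t^i$. Let $r_i$ be the representation of ${}^LM$ on $\hn_i$. For a semisimple parameter $\lambda$, put
\[
\gamma(\lambda,s)=\prod_i\frac{L(1+is,r_i\circ\lambda)\,L(1-is,r_i^\vee\circ\lambda)}{L(is,r_i\circ\lambda)\,L(-is,r_i^\vee\circ\lambda)}.
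\]
Since $\hg/\hm\cong\hn\oplus\hn^\vee$, we have
\begin{equation}\label{ord}
\ord_{s=0}\gamma(\lambda,s)=d\bigl((\hg/\hm)\circ\lambda\bigr).
\end{equation}
Up to a monomial, $L(1-s,U^\vee)/L(s,U)$ is the Artin $\gamma$-factor of $U$. It is therefore unchanged, up to a monomial, when a Weil--Deligne representation is replaced by its semisimplified Weil representation. We use this without further comment.

For $M$ maximal, we say that $(G,M,\sigma)$ has \emph{property} (P) if
\[
\mu(\sigma,s)\sim\gamma(\lambda_\sigma,s).
\]
Neither side changes under twisting by unramified characters of $G$. Hence (P) does not depend on $\nu$, and is preserved by unramified twists of $\sigma$.

\begin{lemma}\label{reduce}
{\rm(i)} Let $\sigma$, $L$ and $\tau$ be as in {\rm(L3)}. Then
\[
\mu(\sigma,s)\sim\prod_\beta\mu^{L_\beta}(\tau,s),\qquad
\gamma(\lambda_\sigma,s)=\prod_\beta\gamma^{L_\beta}(\lambda_\tau,s),
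\]
where $\beta$ runs over the reduced roots of $A_L$ in $N$, and all factors are formed with $\nu|_L$. In particular, if $M$ is maximal, {\rm(P)} for all $(L_\beta,L,\tau)$ implies {\rm(P)} for $(G,M,\sigma)$.

{\rm(ii)} Suppose $F$ has characteristic zero and $M$ is maximal. Let $G'\to G$ induce an isomorphism of adjoint groups, let $M'$ be the preimage of $M$, and let $\sigma'$ be a constituent of the pull-back of $\sigma$. Then {\rm(P)} holds for $(G,M,\sigma)$ if and only if it holds for $(G',M',\sigma')$.
\end{lemma}

\begin{proof}
(i) The first formula follows from the functoriality of intertwining operators and their factorization into operators of rank one \cite[\S\S IV.1, IV.3]{Wal}. The second follows from (L3) and $\hg/\hm=\bigoplus_\beta\hl_\beta/\hl$.

(ii) Pull-back of functions identifies $\Ind_P^G\sigma_s$ with the representation of $G'$ induced from the pull-back of $\sigma_s$. It commutes with the intertwining integrals. So the functions $\mu$ agree up to a constant. The functions $\gamma$ agree by (L1).
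\end{proof}

\subsection{The Arthur $R$-group}\label{dual}

We use the standard duality for Levi subgroups; see \cite[\S3]{Bor} and \cite[\S1]{Art2}. The centralizer of $A_{\hat M}$ in $\hat G$ is $\hat M$. The group $W$ is identified with $N_{\hat G}({}^LM)/\hat M$, and its action on the parameters of $M$ is dual to its action on $M$. The same holds with $M_\alpha$ in place of $G$. We have
\[
\hg/\hm=\bigoplus_\alpha V_\alpha,\qquad V_\alpha=\hm_\alpha/\hm,
\]
and this decomposition sorts the weights of $A_{\hat M}$ according to the line that they span.

For an elliptic parameter $\varphi$ of $M$, the group $S_\varphi$ is reductive. The identity component of $S_\varphi\cap\hat M$ is $A_{\hat M}$, so $A_{\hat M}$ is a maximal torus of $S_\varphi^\circ$. By definition,
\[
W_\varphi=N_{S_\varphi}(A_{\hat M})/Z_{S_\varphi}(A_{\hat M}),\qquad
W_\varphi^\circ=N_{S_\varphi^\circ}(A_{\hat M})/A_{\hat M}.
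\]

\section{Centralizers}

The results of this section are formal, and in substance familiar; compare \cite[\S7]{Art1}, \cite{Hei2} and \cite{GHS}. We write $V^\varphi$ for the vectors of $V$ fixed by the image of $\varphi$.

\begin{lemma}\label{bounded}
Let $V$ be a representation of ${}^LM$ such that $V\circ\varphi$ is bounded on $W_F$. Then $d(V\circ\lambda_\varphi)=\dim V^\varphi$.
\end{lemma}

\begin{proof}
Write $V\circ\varphi=\bigoplus_aU_a\otimes S_a$, where $S_a$ is the irreducible $a$-dimensional representation of $SL_2(\C)$. Then $V\circ\lambda_\varphi$ is the sum of the $U_a\otimes|\cdot|^j$ for $j=\frac{a-1}2,\frac{a-3}2,\dots,\frac{1-a}2$. Since $U_a$ is bounded, such a term contributes $\dim U_a^{W_F}$ to $d$ if $j=0$, the negative of this if $j=-1$, and nothing otherwise. The total for a given $a$ is zero unless $a=1$.
\end{proof}

\begin{lemma}\label{elliptic}
A semisimple parameter $\lambda$ of $M$ equals $\lambda_\varphi$ for an elliptic $\varphi$ if and only if $d(\hm_\der\circ\lambda)=0$. In that case $\varphi$ is unique. If moreover $\lambda=\lambda_\sigma$ with $\sigma\in\mathcal E_2(M)$, then $\varphi$ is bounded.
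\end{lemma}

\begin{proof}
The center of $\hm$ contributes $\dim A_{\hat M}$ to $d(\hm\circ\lambda)$. So the condition says that $d(\hm\circ\lambda)=\dim A_{\hat M}$.

Let $\varphi$ be elliptic. Some power $w$ of a Frobenius element acts trivially on $\hat G$ and has $\varphi(w)=(a,w)$ with $a$ centralizing $\im\varphi$. After passing to a further power, $a\in A_{\hat M}$. Hence $\hm\circ\varphi$ is bounded on $W_F$, and Lemma~\ref{bounded} shows that $\lambda_\varphi$ satisfies the condition. Suppose also that $\lambda_\varphi=\lambda_\sigma$. The map $\hat M\to\widehat{A_M}$ is an isogeny on $A_{\hat M}$. By (L2) it carries $\varphi$ to the parameter of a unitary character of $A_M$. So $a$ is a compact element and $\varphi$ is bounded.

Now assume the condition. Put $Z_\lambda=Z_{\hat M}(\im\lambda)$ and
\[
\mathcal V=\{X\in\hm\mid\operatorname{Ad}(\lambda(w))X=|w|X\text{ for all }w\in W_F\}.
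\]
The group $Z_\lambda$ has finitely many orbits on $\mathcal V$. They correspond bijectively to the parameters $\varphi$ with $\lambda_\varphi=\lambda$, by $\varphi\mapsto X_\varphi=d\varphi\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$; see \cite[\S4]{Vog} and \cite[Proposition 2.2]{GR}. In particular there is exactly one open orbit. As $\hm$ is self-dual,
\[
\dim Z_\lambda-\dim\mathcal V=d(\hm\circ\lambda)=\dim A_{\hat M}.
\]
So the orbit of $X_\varphi$ is open exactly when its stabilizer has dimension $\dim A_{\hat M}$. This stabilizer contains $Z_{\hat M}(\im\varphi)$, so the open orbit gives an elliptic parameter.

Conversely, let $\varphi$ be elliptic. The Lie algebra of the stabilizer of $X_\varphi$ consists of the highest weight vectors for $SL_2(\C)$ that are fixed by $\lambda$. These have weight zero, because $\hm\circ\varphi$ is bounded on $W_F$. So this Lie algebra is $\hm^\varphi$, and the orbit is open.
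\end{proof}

\begin{lemma}\label{weyl}
Let $\varphi$ be an elliptic parameter of $M$. Then $W_\varphi$ is the stabilizer in $W$ of the class of $\varphi$. If $V_\alpha^\varphi\ne0$ then $w_\alpha$ exists, and these $w_\alpha$ generate $W_\varphi^\circ$.
\end{lemma}

\begin{proof}
An element of $S_\varphi$ normalizing $A_{\hat M}$ normalizes $\hat M$, and hence also ${}^LM=\hat M\cdot\im\varphi$. It lies in $\hat M$ exactly when it centralizes $A_{\hat M}$. Conversely, a coset in $N_{\hat G}({}^LM)/\hat M$ fixes the class of $\varphi$ exactly when it meets $S_\varphi$. This proves the first assertion.

The Lie algebra of $S_\varphi$ is $\hg^\varphi$. So the roots of $S_\varphi^\circ$ are the weights of $A_{\hat M}$ in the spaces $V_\alpha^\varphi$. The rank one subgroup attached to a root in $V_\alpha^\varphi$ lies in $\hat M_\alpha$. The reflection in this root is therefore a nontrivial element of $W(M_\alpha,M)$, so it is $w_\alpha$. These reflections generate $W_\varphi^\circ$.
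\end{proof}

\begin{proposition}\label{criterion}
Let $\varphi$ be an elliptic parameter of $\sigma\in\mathcal E_2(M)$. Suppose that for every $\alpha$,
\begin{equation}\label{star}
\mu_\alpha(\sigma)=0\iff V_\alpha^\varphi\ne0.
\end{equation}
Then $W(\sigma)\subset W_\varphi$, $W_\varphi^\circ=W'$, and $R(\sigma)\cong R_{\varphi,\sigma}$. Condition \eqref{star} holds whenever $(M_\alpha,M,\sigma)$ has property {\rm(P)}.
\end{proposition}

\begin{proof}
By (L1), an element of $W(\sigma)$ fixes $\lambda_\sigma$. It then fixes $\varphi$, by the uniqueness in Lemma~\ref{elliptic}. So $W(\sigma)\subset W_\varphi$ by Lemma~\ref{weyl}. The same lemma and \eqref{star} give $W_\varphi^\circ=W'$. By Theorem~\ref{KS},
\[
R_{\varphi,\sigma}=W(\sigma)/W'\cong R(\sigma).
\]
Finally, $\varphi$ is bounded by Lemma~\ref{elliptic}. So (P), \eqref{ord} and Lemma~\ref{bounded} show that $\mu^{M_\alpha}(\sigma,s)$ has order $\dim V_\alpha^\varphi$ at $s=0$.
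\end{proof}

\section{Functional equations}

\subsection{Isolating a place}

\begin{lemma}\label{character}
Let $K/k$ be a finite Galois extension of global fields. Let $S$ be a finite set of places of $k$ containing the archimedean places and a finite place $v$. Let $\ell>[K:k]$ be a prime different from the characteristic. Then there are a Hecke character $\eta$ of finite order and a place $u_0\notin S$, split completely in $K$, such that
\begin{enumerate}
\item[(i)] $\eta_v$ is unramified of order $\ell$, and $\eta_u=1$ for $u\in S\setminus\{v\}$;
\item[(ii)] $\eta$ is unramified outside $u_0$, and has order $\ell$ on $\mathcal O_{u_0}^\times$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta$ be a primitive $\ell$-th root of unity and $K'=K(\zeta)$. Since $[K':k]$ is prime to $\ell$, an $S$-unit that is an $\ell$-th power in $K'$ is the $\ell$-th power of an $S$-unit. Let $K''$ be obtained from $K'$ by adjoining the $\ell$-th roots of all $S$-units. By Kummer theory, some $g\in\Gal(K''/K')$ multiplies $x^{1/\ell}$ by $\zeta^{-v(x)}$ for every $S$-unit $x$.

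By Chebotarev's theorem, $g$ is a Frobenius element above some place $u_0\notin S$ that is prime to $\ell$ and unramified in $K''$. This place splits completely in $K'$. The $\ell$-th power residue symbol gives a character $\chi$ of $\mathcal O_{u_0}^\times$ of order $\ell$, with $\chi(x)=\zeta^{-v(x)}$ for all $S$-units $x$. Hence the character $(x_u)\mapsto\zeta^{v(x_v)}\chi(x_{u_0})$ of
\[
\A_S^\times=\prod_{u\in S}k_u^\times\times\prod_{u\notin S}\mathcal O_u^\times
\]
is trivial on $k^\times\cap\A_S^\times$. The subgroup $k^\times\A_S^\times$ is open and of finite index in the ideles, so this character extends to the required $\eta$.
\end{proof}

Let $k$ be a global field with no real place. Let $\mathbf G$ be a connected reductive $k$-group and $\mathbf P=\mathbf M\mathbf N$ a parabolic subgroup. Let $\nu$ be the determinant of $\mathbf M$ on the Lie algebra of $\mathbf N$, and let $\pi$ be a cuspidal automorphic representation of $\mathbf M(\A)$. Suppose that for each finite place $u$ we are given a semisimple parameter $\lambda_u$ of $\mathbf M(k_u)$, equal to the Satake parameter of $\pi_u$ for almost all $u$. For a Hecke character $\eta$ of finite order, form the products over all finite places
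\[
L_i(s,\eta)=\prod_uL(s,r_i\circ\lambda_u\otimes\eta_u),\qquad
L_i^\vee(s,\eta)=\prod_uL(s,r_i^\vee\circ\lambda_u\otimes\eta_u^{-1}).
\]
They converge in a right half-plane.

\begin{lemma}\label{global}
Assume that all these products continue meromorphically to $\C$, and that
\begin{equation}\label{FE}
L_i(s,\eta)\sim A_i(s)\,L_i^\vee(1-s,\eta),
\end{equation}
where the meromorphic function $A_i$ does not depend on $\eta$. Then $\mu(\pi_v,s)\sim\gamma(\lambda_v,s)$ for every finite place $v$.
\end{lemma}

\begin{proof}
Put $\pi^\eta=\pi\otimes(\eta\circ\nu)$ and $\lambda_u^\eta=\lambda_u\cdot(\hat\nu\circ\eta_u)$, so that $r_i\circ\lambda_u^\eta=r_i\circ\lambda_u\otimes\eta_u^i$. Let $S'$ be a finite set of places containing the archimedean ones. Assume that outside $S'$ all the data are unramified and $\lambda_u$ is the Satake parameter.

The global intertwining operators attached to $\pi^\eta\otimes|\nu|^s$ satisfy
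\[
M_{\mathbf P|\bar{\mathbf P}}(s)\,M_{\bar{\mathbf P}|\mathbf P}(s)=1
\]
by \cite[IV.1.10]{MW}. Apply this to vectors that are spherical outside $S'$, and use the Gindikin--Karpelevich formula. We obtain
\[
\prod_{u\in S'}\mu(\pi_u^\eta,s)\sim
\prod_i\frac{L_i^{S'}(is,\eta^i)\,L_i^{\vee,S'}(-is,\eta^i)}{L_i^{S'}(1+is,\eta^i)\,L_i^{\vee,S'}(1-is,\eta^i)}.
\]
Here the superscript $S'$ denotes a partial $L$-function, and $\mu$ is defined at archimedean places by the same composite of intertwining operators. Now apply \eqref{FE} at $is$ and at $1+is$. This gives
\begin{equation}\label{product}
\prod_{u\in S'}\mu(\pi_u^\eta,s)\sim B(s)\prod_{u\in S',\ u\text{ finite}}\gamma(\lambda_u^\eta,s),
\end{equation}
where $B(s)=\prod_iA_i(is)/A_i(1+is)$ does not depend on $\eta$ or $S'$.

Fix a set $S$ containing $v$ for which \eqref{product} holds with $\eta=1$. Let $K/k$ be a finite Galois extension splitting $\mathbf G$ and $\mathbf M$. Choose $\eta$ and $u_0$ by Lemma~\ref{character}, with $\ell$ larger than every $i$ that occurs.

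At $u_0$ the groups are split, and $\pi_{u_0}$ is a subquotient of an unramified principal series. Each $\eta_{u_0}^i$ is ramified, so $\gamma(\lambda_{u_0}^\eta,s)=1$. By Lemma~\ref{reduce}(i), $\mu(\pi_{u_0}^\eta,s)$ is a product of Plancherel measures of $SL_2$ at unramified twists of the characters $\eta_{u_0}^i$. These have no zeros or poles.

Divide \eqref{product} for $(\eta,S\cup\{u_0\})$ by \eqref{product} for $(1,S)$. The factor $B$ and the factors at $S\setminus\{v\}$ cancel. Write $\eta_v=|\cdot|^t$ and $Q(s)=\mu(\pi_v,s)/\gamma(\lambda_v,s)$. What remains is
\[
Q(s+t)\sim Q(s).
\]
Now $Q$ is a rational function of $q_v^{-s}$, and $q_v^{-t}$ is a primitive $\ell$-th root of unity. So the finite set of zeros and poles of this rational function in $\C^\times$ is stable under the $\ell$-th roots of unity. Since $\ell$ is arbitrarily large, the set is empty.
\end{proof}

\subsection{Function fields}

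\begin{proof}[Proof of Theorem~\ref{mu} in positive characteristic]
By Lemma~\ref{reduce}(i) we may assume that $\sigma$ is supercuspidal, and we may replace it by an unramified twist. By \cite[Theorem 1.1 and \S3]{GaL}, there are then a global function field $k$, a place $v$, groups $\mathbf G\supset\mathbf P=\mathbf M\mathbf N$, and a cuspidal representation $\pi$ of $\mathbf M(\A)$ with central character of finite order, whose localizations at $v$ are $F$, $G\supset P=MN$ and $\sigma$.

V.~Lafforgue \cite{Laf} attaches to $\pi$ a parameter $\rho:\Gal(\bar k/k)\to{}^L\mathbf M(\overline\Q_\ell)$ that matches the Satake parameters at almost all places. Let $\lambda_u$ be the semisimplification of $\rho|_{W_{k_u}}$. Then $\lambda_v=\lambda_\sigma$, by the theorems of Genestier--Lafforgue and Li-Huerta \cite{GeL,LH}. Grothendieck's functional equation for $r_i\circ\rho\otimes\eta$ gives \eqref{FE} with $A_i=1$. Lemma~\ref{global} applies.
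\end{proof}

\section{Levi subgroups of type $A$}

In this section $F$ is a finite extension of $\Q_p$. Fix an imaginary quadratic field $k_0\subset\C$ in which $p$ splits. All our CM fields have the form $k=k^+k_0$, with $k^+$ totally real of even degree.

\subsection{Galois representations}

We use the terminology of \cite[\S\S2.1, 5.1]{BLGGT} and \cite[\S1]{PT}. A weakly compatible system of $\ell$-adic representations of $\Gal(\bar k/k)$ is \emph{regular} if its Hodge--Tate numbers at each embedding of $k$ are distinct. It is \emph{pure} of weight $e$ if its Frobenius eigenvalues at almost all places are Weil numbers of weight $e$.

Fix a complex conjugation $c\in\Gal(\bar k/k^+)$. The system is \emph{totally odd and polarized} if each member $R$ carries a nondegenerate symmetric form with
\[
\langle R(g)a,R(cgc)b\rangle=\xi(g)\langle a,b\rangle,\qquad g\in\Gal(\bar k/k),
\]
where the multipliers $\xi$ form a compatible system of characters of $\Gal(\bar k/k^+)$ equal to $-1$ on every complex conjugation. Let $\epsilon$ be the cyclotomic character. We need two results.

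\begin{enumerate}
\item[(G1)] (\cite[Theorem 2.1.1]{BLGGT}, \cite[\S1]{PT}.) Let $\Pi$ be a regular algebraic, conjugate self-dual, cuspidal representation of $GL_n(\A_k)$. There is a weakly compatible system whose Frobenius-semisimple Weil--Deligne representation at each $u\nmid\ell$ corresponds to $\Pi_u\otimes|\det|^{(1-n)/2}$. It is regular, pure of weight $n-1$, and totally odd and polarized, with $\xi=\epsilon^{1-n}$ on $\Gal(\bar k/k)$. Its Hodge--Tate numbers are determined by $\Pi_\infty$, and those at conjugate embeddings correspond under $h\mapsto n-1-h$.
\item[(G2)] (\cite[Corollary 2.2]{PT}.) Let $R$ be a weakly compatible system that is pure, regular, totally odd and polarized. Then $R$ is strictly compatible. Its completed $L$-function continues meromorphically, and $\Lambda(s,R)=\varepsilon(s,R)\Lambda(1-s,R^\vee)$.
\end{enumerate}

The next lemma is a standard consequence of the trace formula; compare \cite{Clo}.

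\begin{lemma}\label{globalize}
Let $v$ be a place of $k$ above $p$, and $\delta$ a discrete series of $GL_n(k_v)$. For each $k_0$-embedding $\iota:k\to\C$, let $H_\iota$ be a set of $n$ distinct integers. Then there is a representation $\Pi$ as in {\rm(G1)}, with Hodge--Tate numbers $H_\iota$, such that $\Pi_v$ is an unramified twist of $\delta$.
\end{lemma}

\begin{proof}
Since $[k^+:\Q]$ is even, there is a unitary group $\mathbf U$ in $n$ variables for $k/k^+$ that is compact at infinity and quasi-split at all finite places. At the place below $v$ it is $GL_n(k_v)$.

By the trace Paley--Wiener theorem \cite{BDK}, there is $f_v\in C_c^\infty(GL_n(k_v))$ with trace $1$ on the unramified twists of $\delta$ and trace $0$ on all other standard modules. The Plancherel formula gives $f_v(1)>0$. At a second split place $v'$, choose $f_{v'}$ in the same way for a supercuspidal representation. At infinity, take the conjugate of the character of the irreducible representation whose highest weights correspond to the sets $H_\iota$. Elsewhere take the characteristic function of a compact open subgroup. Let $f$ be the product.

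The elements of $\mathbf U(k^+)$ that are conjugate into the support of $f$ have only finitely many characteristic polynomials. After shrinking the subgroup at a third place, only $(X-1)^n$ remains. As $\mathbf U$ is anisotropic, only the identity then contributes to the trace formula. So the trace of $f$ on the automorphic spectrum is a nonzero multiple of $f(1)$, and some automorphic representation has nonzero trace on $f$.

Let $\Pi$ be its base change to $GL_n(\A_k)$, which is compatible with local base change at the split and archimedean places \cite[Corollaire 5.3]{Lab}. Since $\Pi_{v'}$ is supercuspidal, $\Pi$ is cuspidal. Hence $\Pi_v$ is generic, and so is a standard module. It has nonzero trace on $f_v$, so it is an unramified twist of $\delta$.
\end{proof}

\subsection{Global groups}\label{groups}

Until Section~\ref{finish}, $G$ is semisimple and simply connected, $M$ is a maximal Levi subgroup of inner type $A$, and $\sigma$ is a unitary supercuspidal representation of $M$.

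Let $G^*\supset P^*\supset M^*$ be the quasi-split inner forms of $G\supset P\supset M$. The latter groups are obtained from the former by twisting with a class $z\in H^1(F,M^*/Z(G^*))$. Let $E/F$ be a finite Galois extension splitting $G^*$, with group $\Gamma$.

By Krasner's lemma and weak approximation, after enlarging $E$ we can find a Galois extension $K^+/k^+$ of totally real fields, with $[k^+:\Q]$ even, and a place $v^+$ of $k^+$, such that $k^+_{v^+}=F$ and $K^+\otimes_{k^+}F=E$. Put $k=k^+k_0$ and $K=K^+k_0$, and let $v,\bar v$ be the places of $k$ above $v^+$. Then $\Gal(K/k)=\Gamma$, and $\Gamma$ is the decomposition group at both $v$ and $\bar v$. The action of $\Gamma$ on the Dynkin diagram defines quasi-split $k$-groups $\mathbf G^*\supset\mathbf P^*\supset\mathbf M^*$.

Let $\Delta\supset\Delta_M$ be the simple roots of $G^*$ and $M^*$. Every component of $\Delta_M$ has type $A$ and is fixed pointwise by its stabilizer in $\Gamma$. So we can choose one end node in each component in a $\Gamma$-stable way. Let $X$ consist of these nodes together with $\Delta\setminus\Delta_M$. For $x\in X$, let $k_x\subset K$ be the fixed field of the stabilizer of $x$.

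The fundamental weight $\omega_x$ of $\mathbf G^*$ is the highest weight of an irreducible representation of $\mathbf M^*$, defined over $k_x$. Let $n_x$ be its dimension. For $x\in\Delta_M$ this representation restricts to the standard representation of the corresponding factor $SL_{n_x}$ of $\mathbf M^*_\der$. The remaining $\omega_x$ are characters, and they generate the character group of $\mathbf M^*$. We thus obtain an embedding
\[
\mathbf M^*\hookrightarrow\widetilde{\mathbf M}^*=\prod_{x\in X/\Gamma}\Res_{k_x/k}GL_{n_x}
\]
that identifies the derived groups.

Put $\mathbf H=\mathbf M^*/Z(\mathbf G^*)$. By Kottwitz \cite[Theorem 1.2, Proposition 2.6]{Kot}, the sets $H^1(k_v,\mathbf H)$ and $H^1(k_{\bar v},\mathbf H)$ are both identified with the dual of $\pi_0(Z(\hat{\mathbf H})^\Gamma)$. Moreover, some class in $H^1(k,\mathbf H)$ has components $z$ at $v$ and $-z$ at $\bar v$, and is trivial elsewhere. Twisting by it gives $k$-groups $\mathbf G\supset\mathbf P\supset\mathbf M$, which localize to $G\supset P\supset M$ at $v$, and an embedding
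\[
\mathbf M\hookrightarrow\widetilde{\mathbf M}=\prod_{x\in X/\Gamma}\Res_{k_x/k}GL_{m_x}(D_x).
\]
Each division algebra $D_x$ is split outside the two places $v_x,\bar v_x$ of $k_x$ above $v,\bar v$.

Choose a unitary supercuspidal representation $\tilde\sigma=\bigotimes\sigma_x$ of $\widetilde{\mathbf M}(k_v)$ whose restriction contains $\sigma$. Let $\delta_x$ be the Jacquet--Langlands transfer of $\sigma_x$. Apply Lemma~\ref{globalize} to each $(k_x,v_x,\delta_x)$, to get cuspidal representations $\Pi_x$. We choose the sets $H_{x,\iota}$ to be pairwise disjoint sets of powers of one large integer $C$.

\subsection{A compatible system}

The finite form of the $L$-group of $\widetilde{\mathbf M}$ is
\[
\mathcal L=\Bigl(\prod_{x\in X}GL_{n_x}\Bigr)\rtimes\Gamma,
\]
with $\Gamma$ permuting the factors. It surjects onto the finite form of ${}^L\mathbf M$, so each $r_i$ is a representation of $\mathcal L$. With the usual pinnings, $r_i$ is defined over $\Q$. Its weights are distinct, because they are roots of $\hat G$.

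Consider the central cocharacter $\kappa(t)=(t^{n_x-1})_{x\in X}$. It is $\Gamma$-invariant, so its image in $\hat M$ lies in $A_{\hat M}$. This torus is one-dimensional, hence equal to the image of $\hat\nu$. Therefore $r_i(\kappa(t))$ is a scalar $t^{e_i}$.

Let $\rho_x$ be the $\ell$-adic representation attached to $\Pi_x$ by (G1). The sum over $X/\Gamma$ of the representations of $\Gal(\bar k/k)$ induced from the $\rho_x$ acts on a space $\bigoplus_{x\in X}Y_x$, permuting the summands. A choice of bases in the $Y_x$ turns it into a homomorphism
\[
\rho:\Gal(\bar k/k)\longrightarrow\mathcal L(\overline\Q_\ell).
\]
Put $R_i=r_i\circ\rho$.

\begin{lemma}\label{system}
If $C$ is large enough, then for every $i$ and every character $\eta$ of $\Gal(\bar k/k)$ of finite order, the representations $R_i\otimes\eta$ form a weakly compatible system that is pure, regular, totally odd and polarized.
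\end{lemma}

\begin{proof}
Since $r_i$ is defined over $\Q$, the characteristic polynomials of Frobenius for $R_i$ are determined rationally by those for the $\rho_x$. On $\Gal(\bar k/K)$, the representation $R_i$ is an algebraic representation applied to conjugates of the $\rho_x$. Hence $R_i$ is semisimple and de Rham, with Hodge--Tate numbers independent of $\ell$. It is crystalline at the places above $\ell$ where $K$ and all the $\Pi_x$ are unramified. It is pure of weight $e_i$, because $\rho_x$ is pure of weight $n_x-1$. These properties persist after twisting by $\eta$.

\emph{Regularity.} At a $k_0$-embedding of $K$, the Hodge--Tate cocharacter $h$ of $\rho$ has as its coordinates distinct powers of $C$. The Hodge--Tate numbers of $R_i$ are the values on $h$ of the weights of $r_i$. The difference of two weights is a nonzero integer vector that does not depend on $C$, so these values are distinct for large $C$. At the conjugate embedding they are replaced by their differences from $e_i$, and are again distinct.

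\emph{Polarization.} Let $x$ be one of the chosen orbit representatives. By (G1), $Y_x$ has a nondegenerate symmetric form with
\begin{equation}\label{form}
\langle ga,cgc\,b\rangle=\epsilon(g)^{1-n_x}\langle a,b\rangle
\end{equation}
for $g\in\Gal(\bar k/k_x)$. For any $g\in\Gal(\bar k/k)$, the elements $g$ and $cgc$ have the same image in $\Gamma$, so both map $Y_x$ onto $Y_{gx}$. Formula \eqref{form} therefore defines a form on $Y_{gx}$, which does not depend on the choice of $g$.

This form is also symmetric. Indeed, $y=cg^{-1}cg$ lies in $\Gal(\bar k/K)$ and satisfies $cyc=y^{-1}$ and $\epsilon(y)=1$. So \eqref{form} gives $\langle a,yb\rangle=\langle ya,b\rangle$ on $Y_x$. Hence
\[
\langle ga,gb\rangle=\epsilon(g)^{1-n_x}\langle a,yb\rangle
\]
is symmetric in $a$ and $b$.

Now \eqref{form} holds for all $x\in X$ and all $g\in\Gal(\bar k/k)$. Choose orthonormal bases in all the $Y_x$. Let $\theta$ be the automorphism of $\mathcal L$ that is transpose-inverse on each factor and the identity on $\Gamma$. Then \eqref{form} reads
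\begin{equation}\label{theta}
\rho(cgc)=\theta(\rho(g))\,\kappa(\epsilon(g))^{-1}.
\end{equation}

We claim that $\hn_i$ has a nondegenerate symmetric form with
\begin{equation}\label{inv}
\bigl(r_i(m)a,\ r_i(\theta(m))b\bigr)=(a,b),\qquad m\in\mathcal L.
\end{equation}
The compact group $\mathcal K=(\prod_xU(n_x))\rtimes\Gamma$ is Zariski dense in $\mathcal L$, and on it $\theta$ is complex conjugation. Take a positive definite form on the real points of $\hn_i$, extend it to a hermitian form, and average over $\mathcal K$. The result is an invariant positive hermitian form $\mathcal B$ with $\mathcal B(\bar a,\bar b)=\overline{\mathcal B(a,b)}$. Then $(a,b)=\mathcal B(a,\bar b)$ is bilinear, symmetric and nondegenerate. It satisfies \eqref{inv} on $\mathcal K$, hence on $\mathcal L$. Symmetry and \eqref{inv} are linear conditions defined over $\Q$, so such a form exists over $\Q$. This proves the claim.

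By \eqref{theta} and \eqref{inv}, the form polarizes $R_i\otimes\eta$, with multiplier $g\mapsto\epsilon(g)^{-e_i}\eta(g)\eta(cgc)$ on $\Gal(\bar k/k)$. This is the restriction of the character
\[
\xi=\epsilon^{-e_i}\,(\eta\circ\mathrm{Ver})\,\omega_{k/k^+}^{\,e_i+1}
\]
of $\Gal(\bar k/k^+)$, where $\mathrm{Ver}$ is the transfer and $\omega_{k/k^+}$ is the quadratic character. The transfer of a complex conjugation is trivial. So $\xi=-1$ on every complex conjugation.
\end{proof}

\subsection{Plancherel measures}\label{finish}

\begin{proof}[Proof of Theorem~\ref{mu} in characteristic zero]
By Lemma~\ref{reduce} and an unramified twist, we may assume that we are in the situation of Section~\ref{groups}.

Each $\Pi_x$ is square integrable at $v_x$, and by conjugate self-duality also at $\bar v_x$. By the global Jacquet--Langlands correspondence \cite[\S5]{Bad}, it is the transfer of a cuspidal representation of $GL_{m_x}(D_x)$. Together these give a cuspidal representation $\tilde\pi$ of $\widetilde{\mathbf M}(\A)$, and $\tilde\pi_v$ is an unramified twist of $\tilde\sigma$.

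Restriction of functions is a nonzero equivariant map from $\tilde\pi$ to the cusp forms on $\mathbf M(\A)$ with a fixed central character. So there is a cuspidal representation $\pi$ of $\mathbf M(\A)$ such that each $\pi_u$ is a constituent of the restriction of $\tilde\pi_u$.

For a finite place $u$, let $\varphi_u$ be the parameter of $\widetilde{\mathbf M}(k_u)$ defined by the components of the $\Pi_x$ above $u$. Let $\lambda_u$ be the image of $\lambda_{\varphi_u}$ in ${}^L\mathbf M$. For almost all $u$ this is the Satake parameter of $\pi_u$. By (L1), (L2) and (L4), we have $\lambda_v=\lambda_{\pi_v}$.

By (G1), the Weil--Deligne representation of $R_i\otimes\eta$ at $u$ is
\[
r_i\circ\varphi_u\otimes\eta_u|\cdot|^{-e_i/2}.
\]
Lemma~\ref{system} and (G2) now give \eqref{FE}, after a shift of $s$ by $e_i/2$. The function $A_i$ is the quotient of the archimedean factors. As $k$ has no real place, it depends only on the Hodge--Tate numbers, and not on $\eta$. By Lemma~\ref{global}, $(G,M,\pi_v)$ has property (P).

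It remains to pass from $\pi_v$ to $\sigma$. Some unramified twist $\sigma'$ of $\sigma$ is a constituent of the restriction of $\tilde\pi_v$. So $\lambda_{\sigma'}=\lambda_{\pi_v}$ by (L1), and $\sigma'$ and $\pi_v$ are conjugate under $M_{\mathrm{ad}}(F)$. The kernel of $M/Z(G)\to M_{\mathrm{ad}}$ is a torus whose character lattice has the $\Gamma$-stable basis $\Delta\setminus\Delta_M$. By Hilbert's Theorem 90, this map is surjective on $F$-points. Thus $\sigma'$ and $\pi_v$ are conjugate under an $F$-automorphism of $G$ preserving $P$, $M$ and $\nu$. Hence $\mu(\sigma',s)\sim\mu(\pi_v,s)$. So (P) holds for $\sigma'$, and therefore for $\sigma$.
\end{proof}

\section{$R$-groups of discrete series}

We first show that the elliptic parameter in Theorem~\ref{main}(a) exists. The argument is Heiermann's \cite{Hei2}, who assumed a relation between Plancherel measures and parameters. Theorem~\ref{mu} supplies that relation.

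\begin{lemma}\label{exists}
Suppose $F$ has characteristic zero. Let $\sigma\in\mathcal E_2(M)$ have supercuspidal support $(L,\tau)$, with $L$ of inner type $A$. Then $\sigma$ has an elliptic parameter.
\end{lemma}

\begin{proof}
The simply connected cover of $L_\der$ is a product of groups $\Res SL_m(D)$. A constituent of the pull-back of $\tau$ occurs in a supercuspidal representation $\tilde\tau$ of the corresponding product of groups $\Res GL_m(D)$. By (L2) and (L4), $\tilde\tau$ has an elliptic parameter. By (L1), $\hl_\der\circ\lambda_\tau\cong\hl_\der\circ\lambda_{\tilde\tau}$. Lemma~\ref{elliptic} now gives
\[
d(\hl\circ\lambda_\tau)=\dim A_L.
\]

The representation of $M$ induced from $\tau$ has a square integrable subquotient. By Heiermann's theorem \cite[Corollaire 8.7]{Hei1}, the $\mu$-function of $M$ has a pole at $\tau$ of order $\dim A_L-\dim A_M$. That is,
\[
\sum_\beta\ord_{s=0}\mu^{L_\beta}(\tau,s)=\dim A_M-\dim A_L,
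\]
where $\beta$ runs over the reduced roots of $A_L$ in $M$, up to sign. By Theorem~\ref{mu} and \eqref{ord}, the left side equals $d((\hm/\hl)\circ\lambda_\tau)$. Adding the two equalities and using (L3), we get $d(\hm\circ\lambda_\sigma)=\dim A_M$. So $d(\hm_\der\circ\lambda_\sigma)=0$, and Lemma~\ref{elliptic} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, parts {\rm(a)} and {\rm(b)}]
In case (a) the elliptic parameter exists by Lemma~\ref{exists}, and in case (b) it is given. By Theorem~\ref{mu}, $(M_\alpha,M,\sigma)$ has property (P) for every $\alpha$. Proposition~\ref{criterion} gives $R(\sigma)\cong R_{\varphi,\sigma}$.
\end{proof}

\section{Unitary and orthogonal groups}

In this section $F$ has characteristic zero. The following lemma collects known results.

\begin{lemma}\label{classical}
Let $H$ be a product of Weil restrictions of quasi-split groups $U_n$ and $SO_n$. Let $M$ be a Levi subgroup of $H$ and $\sigma\in\mathcal E_2(M)$. Then $\sigma$ has an elliptic parameter, and every $(M_\alpha,M,\sigma)$ has property {\rm(P)}.
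\end{lemma}

\begin{proof}
By (L2) and the inductivity of $L$-factors, we may assume $H=U_n$ or $SO_n$. Arthur and Mok attach an elliptic parameter $\varphi$ to $\sigma$. They show that the intertwining operators, normalized by the Artin factors of $\varphi$, are multiplicative; see \cite[Proposition 2.3.1]{Art3} and \cite[Proposition 3.3.1]{Mok}. For a pair of adjacent parabolic subgroups this says that $\mu^{M_\alpha}(\sigma,s)\sim\gamma^{M_\alpha}(\lambda_\varphi,s)$.

By the compatibility theorem of \cite[\S1.3]{DHKZ} and (L4), we have $\lambda_\varphi=\lambda_\sigma$. For an even orthogonal factor of $M$ this holds up to the outer automorphism, which affects neither ellipticity nor the functions $\gamma^{M_\alpha}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, part {\rm(c)}]
In the first case there are a group $H$ as in Lemma~\ref{classical} and maps $G\leftarrow H_\der\to H$ inducing isomorphisms of adjoint groups. Pull $\sigma$ back to the corresponding Levi subgroup of $H_\der$ and take a constituent. It occurs in a discrete series $\sigma_H$ of the corresponding Levi subgroup of $H$. The existence of an elliptic parameter passes from $\sigma_H$ to $\sigma$, by (L1) and Lemma~\ref{elliptic}. Property (P) passes by Lemma~\ref{reduce}(ii). Proposition~\ref{criterion} applies.

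Now let $G$ be split of type $E_6$, and let $\varphi$ be an elliptic parameter of $\sigma$. If $M$ has type $E_6$ or $D_5$, then $W=1$ and both $R$-groups are trivial. If all simple factors of $M$ have type $A$, part (a) applies. There remains the case where $M$ has type $D_4$, and then every $M_\alpha$ has type $D_5$. We verify \eqref{star}.

We may assume that one of the two conditions in \eqref{star} holds. Then $w_\alpha$ fixes the central character $\omega$ of $\sigma$ on $A_M$. This follows from Theorem~\ref{KS} if $\mu_\alpha(\sigma)=0$, and from Lemma~\ref{weyl} and (L2) if $V_\alpha^\varphi\ne0$.

Pull $\sigma$ back to the Levi subgroup of the simply connected cover $Spin_{10}$ of $M_{\alpha,\der}$, and let $\sigma'$ be a constituent. The center of its derived group $Spin_8$ is $\{1,z_0,z_1,z_2\}\cong(\mathbb Z/2)^2$, where $z_0$ generates the kernel of $Spin_{10}\to SO_{10}$. This center maps into $A_M$, because in simply connected $E_6$ the component group of the center of a Levi subgroup has order dividing $3$.

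The element $w_\alpha$ acts on $Spin_8$ by an outer automorphism that exchanges $z_1$ and $z_2$. Hence $\omega(z_0)=\omega(z_1)\omega(z_2)=1$. So $\sigma'$ occurs in the pull-back of a discrete series of $GL_1\times SO_8\subset SO_{10}$. By Lemmas~\ref{classical} and~\ref{reduce}(ii), $(M_\alpha,M,\sigma)$ has property (P). Thus \eqref{star} holds, and Proposition~\ref{criterion} completes the proof.
\end{proof}

\begin{thebibliography}{BLGGT}

\bibitem[Art1]{Art1} J. Arthur, Unipotent automorphic representations: conjectures, \emph{Ast\'erisque} \textbf{171--172} (1989), 13--71.

\bibitem[Art2]{Art2} J. Arthur, On the transfer of distributions: weighted orbital integrals, \emph{Duke Math. J.} \textbf{99} (1999), 209--283.

\bibitem[Art3]{Art3} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. \textbf{61}, 2013.

\bibitem[Bad]{Bad} A. I. Badulescu, Global Jacquet--Langlands correspondence, multiplicity one and classification of automorphic representations, \emph{Invent. Math.} \textbf{172} (2008), 383--438.

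\bibitem[BG1]{BG1} D. Ban and D. Goldberg, $R$-groups and parameters, \emph{Pacific J. Math.} \textbf{255} (2012), 281--303.

\bibitem[BG2]{BG2} D. Ban and D. Goldberg, $R$-groups, elliptic representations, and parameters for $GSpin$ groups, arXiv:1301.2829.

\bibitem[BLGGT]{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, Potential automorphy and change of weight, \emph{Ann. of Math.} \textbf{179} (2014), 501--609.

\bibitem[BDK]{BDK} J. Bernstein, P. Deligne and D. Kazhdan, Trace Paley--Wiener theorem for reductive $p$-adic groups, \emph{J. Analyse Math.} \textbf{47} (1986), 180--192.

\bibitem[Bor]{Bor} A. Borel, Automorphic $L$-functions, \emph{Proc. Sympos. Pure Math.} \textbf{33}, Part 2 (1979), 27--61.

\bibitem[CL]{CL} K. F. Chao and W.-W. Li, Dual $R$-groups of the inner forms of $SL(N)$, \emph{Pacific J. Math.} \textbf{267} (2014).

\bibitem[Ch]{Ch} K. Choiy, On compatibility in restriction of Arthur's conjecture for $R$-groups, arXiv:2201.05087.

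\bibitem[CG]{CG} K. Choiy and D. Goldberg, Transfer of $R$-groups between $p$-adic inner forms of $SL_n$, arXiv:1211.5054; Invariance of $R$-groups between $p$-adic inner forms of quasi-split classical groups, arXiv:1310.2625; Behavior of $R$-groups for $p$-adic inner forms of quasi-split special unitary groups, arXiv:1605.05299.

\bibitem[Clo]{Clo} L. Clozel, On limit multiplicities of discrete series representations in spaces of automorphic forms, \emph{Invent. Math.} \textbf{83} (1986), 265--284.

\bibitem[CST]{CST} J. Cogdell, F. Shahidi and T.-L. Tsai, Local Langlands correspondence for $GL_n$ and the exterior and symmetric square $\varepsilon$-factors, \emph{Duke Math. J.} \textbf{166} (2017).

\bibitem[DHKZ]{DHKZ} P. Daniels, P. van Hoften, D. Kim and M. Zhang, Igusa stacks and the cohomology of Shimura varieties II, arXiv:2603.24921.

\bibitem[DS]{DS} T. Deng and D. She, Stability of the exterior cube $\gamma$-factors for $GL(6)$, arXiv:2606.28091.

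\bibitem[FS]{FS} L. Fargues and P. Scholze, Geometrization of the local Langlands correspondence, arXiv:2102.13459.

\bibitem[GHS]{GHS} W. T. Gan, M. Harris and W. Sawin, Local parameters of supercuspidal representations, with an appendix by R. Beuzart-Plessis, arXiv:2109.07737.

\bibitem[GaL]{GaL} W. T. Gan and L. Lomel\'i, Globalization of supercuspidal representations over function fields and applications, \emph{J. Eur. Math. Soc.} \textbf{20} (2018), 2813--2858.

\bibitem[GS]{GS} W. T. Gan and G. Savin, The local Langlands conjecture for $G_2$, \emph{Forum Math. Pi} \textbf{11} (2023).

\bibitem[GeL]{GeL} A. Genestier and V. Lafforgue, Chtoucas restreints pour les groupes r\'eductifs et param\'etrisation de Langlands locale, arXiv:1709.00978.

\bibitem[GR]{GR} B. Gross and M. Reeder, Arithmetic invariants of discrete Langlands parameters, \emph{Duke Math. J.} \textbf{154} (2010), 431--508.

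\bibitem[HKW]{HKW} D. Hansen, T. Kaletha and J. Weinstein, On the Kottwitz conjecture for local shtuka spaces, \emph{Forum Math. Pi} \textbf{10} (2022).

\bibitem[Hei1]{Hei1} V. Heiermann, D\'ecomposition spectrale et repr\'esentations sp\'eciales d'un groupe r\'eductif $p$-adique, \emph{J. Inst. Math. Jussieu} \textbf{3} (2004), 327--395.

\bibitem[Hei2]{Hei2} V. Heiermann, Orbites unipotentes et p\^oles d'ordre maximal de la fonction $\mu$ de Harish-Chandra, \emph{Canad. J. Math.} \textbf{58} (2006), 1203--1228.

\bibitem[Hen]{Hen} G. Henniart, Correspondance de Langlands et fonctions $L$ des carr\'es ext\'erieur et sym\'etrique, \emph{Int. Math. Res. Not.} (2010), 633--673.

\bibitem[HL]{HL} G. Henniart and L. Lomel\'i, Asai cube $L$-functions and the local Langlands conjecture, arXiv:1701.01516.

\bibitem[Keys]{Keys} C. D. Keys, $L$-indistinguishability and $R$-groups for quasi-split groups: unitary groups in even dimension, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{20} (1987), 31--64.

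\bibitem[KiS]{KiS} H. Kim and F. Shahidi, Functorial products for $GL_2\times GL_3$ and the symmetric cube for $GL_2$, \emph{Ann. of Math.} \textbf{155} (2002), 837--893.

\bibitem[KS]{KS} A. Knapp and E. Stein, Intertwining operators for semisimple groups, \emph{Ann. of Math.} \textbf{93} (1971), 489--578.

\bibitem[Kot]{Kot} R. Kottwitz, Stable trace formula: elliptic singular terms, \emph{Math. Ann.} \textbf{275} (1986), 365--399.

\bibitem[Lab]{Lab} J.-P. Labesse, Changement de base CM et s\'eries discr\`etes, in \emph{On the stabilization of the trace formula}, International Press, 2011, 429--470.

\bibitem[Laf]{Laf} V. Lafforgue, Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale, \emph{J. Amer. Math. Soc.} \textbf{31} (2018), 719--891.

\bibitem[LH]{LH} S. D. Li-Huerta, Local-global compatibility over function fields, arXiv:2301.09711.

\bibitem[MW]{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.

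\bibitem[Mok]{Mok} C. P. Mok, Endoscopic classification of representations of quasi-split unitary groups, \emph{Mem. Amer. Math. Soc.} \textbf{235} (2015).

\bibitem[PT]{PT} S. Patrikis and R. Taylor, Automorphy and irreducibility of some $l$-adic representations, \emph{Compos. Math.} \textbf{151} (2015), 207--229.

\bibitem[Sha]{Sha} F. Shahidi, A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups, \emph{Ann. of Math.} \textbf{132} (1990), 273--330.

\bibitem[Shel]{Shel} D. Shelstad, $L$-indistinguishability for real groups, \emph{Math. Ann.} \textbf{259} (1982), 385--430.

\bibitem[Sil]{Sil} A. Silberger, The Knapp--Stein dimension theorem for $p$-adic groups, \emph{Proc. Amer. Math. Soc.} \textbf{68} (1978), 243--246; Correction, \textbf{76} (1979), 169--170.

\bibitem[Tad]{Tad} M. Tadi\'c, Notes on representations of non-archimedean $SL(n)$, \emph{Pacific J. Math.} \textbf{152} (1992), 375--396.

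\bibitem[Vog]{Vog} D. Vogan, The local Langlands conjecture, \emph{Contemp. Math.} \textbf{145} (1993), 305--379.

\bibitem[Wal]{Wal} J.-L. Waldspurger, La formule de Plancherel pour les groupes $p$-adiques, d'apr\`es Harish-Chandra, \emph{J. Inst. Math. Jussieu} \textbf{2} (2003), 235--333.

\bibitem[Xu]{Xu} B. Xu, $L$-packets of quasisplit $GSp(2n)$ and $GO(2n)$, \emph{Math. Ann.} \textbf{370} (2018), 71--189.

\end{thebibliography}

\end{document}
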